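\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Qb{\overline{\mathbb Q}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\Aut{\operatorname{Aut}}
\def\Hom{\operatorname{Hom}}
\def\Ind{\operatorname{Ind}}
\def\aInd{{}^{\rm a}\!\operatorname{Ind}}
\def\res{\operatorname{res}}
\def\bres{\overline{\operatorname{res}}}
\def\g{\mathfrak g}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\w{{\sf w}}
\def\<{\langle}
\def\>{\rangle}

\title[Ratios of critical values of Langlands--Shahidi $L$-functions]{On ratios of critical values of Langlands--Shahidi $L$-functions over totally imaginary fields}
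\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a maximal Levi subgroup of a split semisimple group over a totally imaginary number field. Deligne's conjecture predicts that the ratio of two successive critical values of a Langlands--Shahidi $L$-function of $M$ is an algebraic multiple of a power of $\pi$. We prove this from the centre rightwards, for all split groups, whenever the $L$-values in the constant term of the Eisenstein series are all critical. The result covers the $L$-functions of degrees $27$ and $56$ of $E_6$ and $E_7$, half-spin $L$-functions up to degree $64$, the exterior cube up to $\GL_8$, and the triple product for $\GL_2\times\GL_3\times\GL_5$. The proof needs neither multiplicity one nor a Manin--Drinfeld principle. Over CM fields we also obtain Galois equivariance when $M$ is of type $A$ or the weight is regular.
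\end{abstract}

\maketitle

\section{Introduction}

The conjecture of Deligne \cite{De} expresses each critical value of a motivic $L$-function through one of two periods $c^\pm$. Over a totally imaginary field the two periods agree up to an algebraic factor (cf.\,\cite{DR}). The ratio of two successive critical values should therefore be algebraic, up to an explicit power of $\pi$. This prediction makes sense for automorphic $L$-functions even when no motive is known.

Harder \cite{Ha} proved it for Hecke characters by means of the Eisenstein cohomology of $\GL_2$. Harder and Raghuram \cite{HR} developed the method for $\GL_n\times\GL_{n'}$ over totally real fields, where a relative period intervenes. Raghuram \cite{Ra} treated $\GL_n\times \GL_{n'}$ over totally imaginary fields, and Bhagwat and Raghuram \cite{BR} treated $\GL_1\times{\rm O}(2n)$. Castellano, Chen, Darshan and Raghuram \cite[\S\,7.3]{CCDR} obtain ratios of triple product $L$-values in cases that can be reduced to \cite{HR} by a functorial transfer. For cross ratios of Rankin--Selberg $L$-values, see Chen \cite{Ch}.

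The method is expected to apply to every $L$-function in the constant term of an Eisenstein series. Among the exceptional groups, Hosseinijafari considered $G_2$ in \cite{Ho1}, and in \cite{Ho2} gave a root-theoretic form of the combinatorial lemma that links critical points to Kostant representatives. A global obstacle remains. The arguments of \cite{HR} and \cite{Ra} isolate the inducing representation as a rational direct summand of the boundary cohomology, using the Jacquet--Shalika classification theorem. No such theorem is available for the Levi subgroups of, say, $E_8$. In this paper we avoid that step and prove the rationality theorem for all split groups.

\subsection{Main result}\label{SS:main}

Let $F$ be a totally imaginary field of degree $2d$ and discriminant $D_F$, and let $\A$ be its ring of adeles. Let $G$ be a split, semisimple and simply connected group, with a maximal torus and a Borel subgroup $T\subset B$. Let $P=MN$ be a standard maximal parabolic subgroup and $\varpi$ its fundamental weight, which is a character of $M$. The \emph{grade} of a root $\alpha$ in $N$ is the integer $\<\varpi,\alpha^\vee\>$. It takes the values $1,\dots,\ell$. The dual group $\widehat M$ acts on the Lie algebra of $\widehat N$ by $r_1\oplus\cdots\oplus r_\ell$, where the weights of $r_i$ are the $\alpha^\vee$ of grade $i$. Put $n_i=\dim r_i$ and $n=\dim N$.

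Let $\Pi$ be an irreducible cuspidal automorphic representation of $M(\A)$. Let $\w\in\Z$, and let $\lambda=(\lambda_\tau)$ be a family of characters of $T$ indexed by the embeddings $\tau:F\to\C$. We say that $\Pi$ is \emph{of type} $(\lambda;\w)$ if the following hold at each archimedean place $v=\{\tau,\bar\tau\}$:
\begin{itemize}
\item $\lambda_\tau+\lambda_{\bar\tau}=\w\varpi$, and $\<\lambda_\tau,\alpha^\vee\>\neq0$ for all roots $\alpha$ of $M$.
\item $\Pi_v$ is the principal series induced from $\chi_v(t)=\tau(\lambda_\tau(t))\,\bar\tau(\lambda_{\bar\tau}(t))$.
\end{itemize}
In other words, $\Pi\otimes\delta_P^{1/2}$ is cohomological and essentially tempered at infinity. The twist $\Pi\otimes|\varpi|^{-\w/2}$ is unitary, so the centre of $L(s,\Pi,r_1)$ is $s=(1-\w)/2$.

Put $a_{\tau,\alpha}=\<\lambda_\tau,\alpha^\vee\>$. The factor $L(s,\Pi_v,r_i)$ is the product of $\Gamma_\C(s+\max(a_{\tau,\alpha},a_{\bar\tau,\alpha}))$ over the roots of grade $i$. Hence $0$ and $1$ are critical for all the $L(s,\Pi,r_i)$ exactly when
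\begin{equation}\label{E:crit}
a_{\tau,\alpha}\cdot a_{\bar\tau,\alpha}<0\quad\text{for all $\tau$ and all roots $\alpha$ in $N$.}
\end{equation}
Other pairs of successive integers are reached by twisting $\Pi$ by powers of $|\varpi|$. Let $S$ be a sufficiently large finite set of places, and define
\begin{align*}
R_i(\Pi)&=\frac{(2\pi)^{dn_i}}{|D_F|^{n_i/2}}\cdot\frac{L^S(s,\Pi,r_i)}{L^S(s+1,\Pi,r_i)}\bigg|_{s=0},&
R(\Pi)&=\frac{(2\pi)^{dn}}{|D_F|^{n/2}}\cdot\prod_{i=1}^\ell\frac{L^S(is,\Pi,r_i)}{L^S(is+1,\Pi,r_i)}\bigg|_{s=0}.
\end{align*}
These are values of meromorphic functions \cite{La}. For $\sigma\in\Aut(\C)$, the conjugate ${}^\sigma\Pi$ is defined in \S\,\ref{SS:Levi}. Its Satake parameters are the $\sigma$-conjugates of those of $\Pi$. Deligne's conjecture leads to the following statement.

\begin{conj}\label{C:main}
Suppose that $0$ and $1$ are critical for $L(s,\Pi,r_i)$ and that $L^S(1,\Pi,r_i)\neq0$. Then $R_i(\Pi)\in\Qb$. If $F$ is a CM field, then $\sigma(R_i(\Pi))=R_i({}^\sigma\Pi)$ for all $\sigma\in\Aut(\C)$.
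\end{conj}

We prove the following theorem.

\begin{thm}\label{T:main}
Let $\Pi$ be of type $(\lambda;\w)$. Assume \eqref{E:crit} and $\w\geq1$.
\begin{itemize}
\item[(1)] The value $R(\Pi)$ is finite and algebraic.
\item[(2)] Suppose $\Pi$ is globally generic. Then for every $i$ the values $L^S(0,\Pi,r_i)$ and $L^S(1,\Pi,r_i)$ are finite, the second is non-zero, and $R_i(\Pi)\in\Qb$.
\item[(3)] Suppose $F$ is a CM field. Suppose also that all simple factors of $M$ are of type $A$, or that $|a_{\tau,\alpha}|\geq2$ for all $\tau$ and all roots $\alpha$ of $M$. Then ${}^\sigma\Pi$ is cuspidal and $\sigma(R(\Pi))=R({}^\sigma\Pi)$ for all $\sigma\in\Aut(\C)$. If $\Pi$ is globally generic, then $\sigma(R_i(\Pi))=R_i({}^\sigma\Pi)$ for every $i$.
\end{itemize}
\end{thm}

The exceptional groups provide, among others, the following representations $r_1$ (cf.\,\cite{La}, \cite{Sh}).
\[
\begin{array}{c|l}
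G&\text{type of $M$ and representation $r_1$}\\ \hline
F_4&C_3:\ \text{spin},\ 8;\qquad B_3:\ 14\\
E_6&D_5:\ \text{half-spin},\ 16;\qquad A_5:\ \wedge^3;\qquad A_1A_2A_2:\ 2\otimes3\otimes3\\
E_7&E_6:\ 27;\qquad D_6:\ \text{half-spin},\ 32;\qquad A_6:\ \wedge^3;\qquad A_1A_2A_3:\ 2\otimes3\otimes4\\
E_8&E_7:\ 56;\qquad D_7:\ \text{half-spin},\ 64;\qquad A_7:\ \wedge^3;\qquad A_1A_2A_4:\ 2\otimes3\otimes5
\end{array}
\]
In two situations \eqref{E:crit} only asks that $0$ and $1$ be critical for $r_1$. The first is $\ell=1$, which includes the degrees $16$ and $27$ above. The second is that $L(s,\Pi,r_1)$ is \emph{one-sided}: for each $\tau$, the differences $a_{\tau,\alpha}-a_{\bar\tau,\alpha}$ with $\alpha$ of grade one all have the same sign. Indeed, a coroot of higher grade is a sum of coroots of grade one. Over a CM field, any $\Pi$ becomes one-sided after a twist by a Hecke character of sufficiently large infinity type.

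\begin{cor}\label{C:GL}
Let $F$ be a CM field and $\chi$ an algebraic Hecke character of $F$. Let $L^S(s)$ be the twist by $\chi$, in the motivic normalization, of one of the following $L$-functions of regular algebraic cuspidal representations:
\begin{itemize}
\item the triple product $L$-function for $\GL_2\times\GL_3\times\GL_k$ with $k=3,4,5$;
\item the exterior cube $L$-function for $\GL_k$ with $k=6,7,8$.
\end{itemize}
Let $n_1$ be its degree, and ${}^\sigma\!L^S(s)$ the $L$-function of the conjugate data. Assume that it is one-sided. Let $m$ and $m+1$ be critical integers, with $m$ at or to the right of the centre. Then for all $\sigma\in\Aut(\C)$,
\[
\sigma\left(\frac{(2\pi)^{dn_1}}{|D_F|^{n_1/2}}\cdot\frac{L^S(m)}{L^S(m+1)}\right)=\frac{(2\pi)^{dn_1}}{|D_F|^{n_1/2}}\cdot\frac{{}^\sigma\!L^S(m)}{{}^\sigma\!L^S(m+1)}.
\]
In particular, if $m$ is the centre, then the vanishing of $L^S(m)$ is invariant under $\Aut(\C)$.
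\end{cor}

\begin{rmk}
No self-duality is assumed, and $r_1\circ\Pi$ may be far from regular. For instance, the exterior cube of a representation of $\GL_8$ of weight zero has Hodge numbers up to $6$.
\end{rmk}

\begin{rmk}
Theorem \ref{T:main} does not give Conjecture \ref{C:main} in full. We do not treat points to the left of the centre, or pairs that are critical for $r_1$ but not for some higher $r_i$. In the latter case the two constant terms no longer meet in the same cohomological degree (cf.\,\cite{Ho2}). We also make no claim about individual critical values.
\end{rmk}

\subsection{An outline of the proof}

The proof has two ingredients:
\begin{itemize}
\item[(1)] The computation over $\C$ of the $\Pi$-components of the restrictions of a cohomology class to $P$ and to its opposite (Theorem \ref{T:Eis}).
\item[(2)] A lemma on linear relations (Lemma \ref{L:pencil}), which is an elementary part of Kronecker's theory of pencils.
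\end{itemize}
The first follows Harder's method. The two restriction maps define a subspace $\Gamma\subset\mathcal M\oplus\mathcal M$, where $\mathcal M$ is the multiplicity space of the finite part of $\Pi\otimes\delta_P^{1/2}$ in the interior cohomology of $M$. This subspace is defined over $\Qb$. We cannot describe it completely, since other automorphic forms may share that finite part. Over $\C$, however, one direct summand of $\Gamma$ is the graph of a scalar $c\in\Q^\times\cdot R(\Pi)$. We do not know that this summand is rational, and we do not need to. Its presence forces the dimension of $\{x\mid(x,tx)\in\Gamma\}$ to jump at $t=c$, and the jumps of a rational pencil are algebraic. We then separate the factors $R_i(\Pi)$ by Shahidi's induction on $\ell$.

The rational structures are set up in \S\,\ref{S:coh}, and the main result is deduced in \S\,\ref{S:proof}. The local operators are studied in \S\,\ref{S:local}, and Theorem \ref{T:Eis} is proved in \S\,\ref{S:Eis}.

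\subsection{Notation}

The groups $G,T,B,P$ are taken over $\Q$. We write $\bar P=M\bar N$ for the opposite of $P$, $B_M=B\cap M$, $\delta=\delta_P$, and $\rho_N$ for half the sum of the roots in $N$. Normalized and unnormalized induction are denoted by $\Ind$ and $\aInd$. Let $\theta$ be a Chevalley involution of $G$ that inverts $T$. For $v\mid\infty$ put $K_v=\{g\in G(F_v)\mid\theta(\bar g)=g\}$. Let $K=\prod_{v\mid\infty}K_v$ and $K_M=K\cap M(F_\infty)$. These groups are connected. Let $K^S=\prod_{v\notin S}G(\mathcal O_v)$. A Lie algebra with subscript $v$ or $\infty$ is the complexified Lie algebra of the corresponding real group. Thus $\g_v=\g_\C\oplus\g_\C$. Put
\[
b_0=\dim B_M-\dim T,\qquad b=db_0,\qquad q=b+dn,\qquad \Pi^\natural=\Pi\otimes\delta^{1/2}.
\]
The measure on $F_v$ is twice the Lebesgue measure if $v\mid\infty$, and gives $\mathcal O_v$ volume one otherwise. Root coordinates then give measures on the groups $\bar N(F_v)$. Their product is $|D_F|^{n/2}$ times the Tamagawa measure. From now on $\Pi$ satisfies the standing assumptions of Theorem \ref{T:main}.

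\section{Rational structures on cohomology}\label{S:coh}

\subsection{Coefficient systems}

By \eqref{E:crit}, each $\lambda_\tau$ is regular for $G$. Since $G$ is simply connected, it has an irreducible representation $E_\tau$ over $\Q$ whose dual has infinitesimal character $\lambda_\tau$. Let $E=\bigotimes_\tau E_{\tau,\C}$, with $G(F)$ acting on the $\tau$-th factor through $\tau$.

We use Kostant's theorem \cite[III.3.1]{BW}. The $M$-module $\bigwedge^\bullet\n^*\otimes E_\tau$ contains exactly once the irreducible module $W_\tau$ whose dual has infinitesimal character $\lambda_\tau+\rho_N$. This module is a direct summand of the complex that computes $H^\bullet(\n,E_\tau)$. Its degree is the number of roots $\alpha$ in $N$ with $a_{\tau,\alpha}>0$. For $\bar\n$ and $\lambda_\tau-\rho_N$ we obtain likewise a module $\bar W_\tau\simeq W_\tau\otimes2\rho_N$. Its degree is the number of roots $\alpha$ in $N$ with $a_{\tau,\alpha}<0$.

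It follows from \eqref{E:crit} that $W_v=W_\tau\otimes W_{\bar\tau}$ and $\bar W_v=\bar W_\tau\otimes\bar W_{\bar\tau}$ both lie in degree $n$. This is the part of the combinatorial lemma of \cite{Ra} and \cite{Ho2} that we need. Taking products over $v$ and extending scalars to $\C$, we get
\[
W\subset{\textstyle\bigwedge^{dn}}\n_\infty^*\otimes E,\qquad \bar W\subset{\textstyle\bigwedge^{dn}}\bar\n_\infty^*\otimes E.
\]
The character $\delta_\infty$ is algebraic, and $\bar W\simeq W\otimes\delta_\infty$. We always use the isomorphism
\begin{equation}\label{E:phi}
\phi:W\otimes\delta_\infty\longrightarrow\bar W
\end{equation}
constructed in Proposition \ref{P:arch} below. It is defined over $\Qb$. If $F$ is a CM field, it is compatible with $\Aut(\C)$.

\subsection{Restriction to the parabolic subgroups}\label{SS:res}

Let $H^\bullet(G,E)$ be the direct limit, over open compact subgroups $K_f$, of the cohomology of $G(F)\backslash G(\A)/KK_f$ with coefficients in $E$. For $M$ we use the same notation, and also divide by the central subgroup $\R_{>0}$. This does not change the homotopy type. Put
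\[
H=H^b(M,W),
\]
and let $H_!\subset H$ be the image of the cohomology with compact support.

The cohomology of $P(F)\backslash G(\A)/K$ with coefficients in $E$ is
\[
\aInd_{P(\A_f)}^{G(\A_f)}\bigoplus_{j}H^{\bullet-j}(M,H^j(\n_\infty,E)),
\]
by the theorems of Nomizu--van Est and Kostant (cf.\,\cite{Sc}, \cite[Chapter 4]{HR}). We pull back to this space and project to the summand attached to $W$, and we do the same for $\bar P$. This gives maps
\[
\res:H^q(G,E)\longrightarrow\aInd_{P(\A_f)}^{G(\A_f)}H,\qquad
\bres:H^q(G,E)\longrightarrow\aInd_{\bar P(\A_f)}^{G(\A_f)}(H\otimes\delta_f^{-1}).
\]
In the second map we have used \eqref{E:phi} and the fact that $\delta_\infty\delta_f$ is trivial on $M(F)$.

On differential forms, the two maps are given by the constant term followed by the projection to $W$ or $\bar W$. Both maps are topological and $\delta_f$ has rational values, so they are defined over $\Qb$. For $\sigma\in\Aut(\C)$ put ${}^\sigma\!\lambda=(\lambda_{\sigma^{-1}\circ\tau})$. Conjugating the coefficients gives $\sigma$-linear isomorphisms from the cohomology groups for $\lambda$ to those for ${}^\sigma\!\lambda$. If $F$ is a CM field, then ${}^\sigma\!\lambda$ satisfies the same conditions as $\lambda$, and these isomorphisms commute with $\res$ and $\bres$.

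\subsection{Cuspidal classes on the Levi subgroup}\label{SS:Levi}

By \cite[III.3.3]{BW}, the groups $H^j(\m_v,K_{M,v};\Pi_v^\natural\otimes W_v)$ vanish for $j<b_0$, and have dimension one for $j=b_0$. Let $\mathcal A_\Pi$ be the $\Pi$-isotypic space of cusp forms on $M(\A)$, and put
\[
H_\Pi=H^b(\m_\infty,K_M;\mathcal A_\Pi\otimes\delta^{1/2}\otimes W)\neq0.
\]
This is a subspace of $H_!$ by Borel \cite{Bo}. The decomposition of automorphic forms by cuspidal support \cite{Fr}, \cite{FS} provides an $M(\A_f)$-equivariant projector $e:H\to H_\Pi$. Define
\[
\mathcal M=\Hom_{M(\A_f)}(\Pi_f^\natural,H_!),\qquad \mathcal M_0=e\mathcal M=\Hom_{M(\A_f)}(\Pi_f^\natural,H_\Pi).
\]
Interior classes are represented by harmonic forms in the discrete spectrum \cite{BG}. So $H_!$ is admissible and semisimple. As it is defined over $\Qb$, the representation $\Pi_f^\natural$ has a model over $\Qb$, and the finite-dimensional space $\mathcal M$ has a $\Qb$-structure. We do not assert that $e$ or $\mathcal M_0$ is defined over $\Qb$.

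For a CM field $F$, let ${}^\sigma\Pi$ be the representation of $M(\A)$ with archimedean part of type $({}^\sigma\!\lambda;\w)$ and with $({}^\sigma\Pi)^\natural_f={}^\sigma(\Pi_f^\natural)$. Half the sum of the positive roots of $G$ is a character of $T$, so $\delta_B^{1/2}$ has rational values at the finite places. Hence $\sigma$ carries the Satake parameters of $\Pi$ to those of ${}^\sigma\Pi$.

\begin{lemma}\label{L:conj}
Under the assumptions of Theorem \ref{T:main}-(3), every ${}^\sigma\Pi$ is cuspidal, and $\mathcal M=\mathcal M_0$ for every ${}^\sigma\Pi$.
\end{lemma}

\begin{proof}
The representation ${}^\sigma(\Pi_f^\natural)$ occurs in the interior cohomology for ${}^\sigma\!\lambda$. Let $\Pi'$ be any representation in the discrete spectrum that has this finite part and has cohomology with these coefficients. It suffices to show that $\Pi'$ is cuspidal and that $\Pi'_\infty$ is essentially tempered. Indeed, such a cohomological representation of a complex group is determined by its infinitesimal character.

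Suppose $|a_{\tau,\alpha}|\geq2$ for the roots of $M$. Then the coefficient system has regular highest weight. So $\Pi'_\infty$ is essentially tempered by \cite{VZ}, and $\Pi'$ is cuspidal by \cite{Wa}.

Suppose instead that $M_{\rm der}=\prod_j\SL_{k_j}$. The standard representations of the factors extend to $M$. Together with $\varpi$ they embed $M$ in $\widetilde M=\prod_j\GL_{k_j}\times\GL_1$, which has the same derived group. Every discrete (resp.\,cuspidal) representation of $M(\A)$ occurs in the restriction of a discrete (resp.\,cuspidal) representation of $\widetilde M(\A)$ \cite[Chapter 4]{HS}. Thus the finite components of $\Pi$ are generic, and so are those of $\Pi'$. A discrete representation of $\widetilde M(\A)$ with generic finite components is cuspidal \cite{MW89}, hence generic at all places. So $\Pi'$ is cuspidal, and $\Pi'_\infty$ is generic, cohomological and essentially unitary. It is therefore essentially tempered.
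\end{proof}

\section{Proof of main result}\label{S:proof}

\subsection{The relation between the two constant terms}

Let $I$ and $\bar I$ be the spaces of $K^S$-fixed vectors in
\[
\Ind_P^G\Pi_f=\aInd_P^G\Pi_f^\natural\qquad\text{and}\qquad\Ind_{\bar P}^G\Pi_f=\aInd_{\bar P}^G(\Pi_f^\natural\otimes\delta_f^{-1}).
\]
They are defined over $\Qb$. We regard $\mathcal M\otimes I$ and $\mathcal M\otimes\bar I$ as subspaces of the targets of $\res$ and $\bres$. For each place $v$, integration over $\bar N(F_v)$ defines the meromorphic operator
\[
J_v(s):\Ind_P^G(\Pi_v\otimes|\varpi|^s)\longrightarrow\Ind_{\bar P}^G(\Pi_v\otimes|\varpi|^s).
\]
Let $J_S(s)$ be the tensor product of the $J_v(s)$ over the finite places in $S$. If it is holomorphic at $s=0$, let $J:I\to\bar I$ be the map that is $J_S(0)$ at $S$ and matches the normalized spherical vectors outside $S$. Put
\begin{equation}\label{E:c}
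c(\Pi)=R(\Pi)\cdot\prod_{v\mid\infty}\ \prod_{\alpha\text{ in }N}\max(a_{\tau,\alpha},a_{\bar\tau,\alpha})^{-1}.
\end{equation}
The double product is a positive rational number. For a CM field it is unchanged when $\lambda$ is replaced by ${}^\sigma\!\lambda$.

\begin{thm}\label{T:Eis}
The value $R(\Pi)$ is finite. If $J_S(s)$ has a pole at $s=0$, then $R(\Pi)=0$. Otherwise the following hold, with $c=c(\Pi)$.
\begin{itemize}
\item[(1)] For $x\in\mathcal M_0$ and $f\in I$, there is a class $\eta\in H^q(G,E)^{K^S}$ with $\res\eta=x\otimes f$ and $\bres\,\eta=c\,x\otimes Jf$.
\item[(2)] Every $\eta\in H^q(G,E)^{K^S}$ satisfies $e(\bres\,\eta)=(c\otimes J)(e(\res\eta))$.
\end{itemize}
\end{thm}

The proof is given in \S\,\ref{S:Eis}. We combine the theorem with the following lemma. Let $X$ be a finite-dimensional complex vector space and $\Gamma\subset X\oplus X$ a subspace. For $t\in\C$ put
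\[
d_\Gamma(t)=\dim\{x\in X\mid(x,tx)\in\Gamma\}.
\]
Let ${\rm Sp}(\Gamma)$ be the set of $t$ at which $d_\Gamma$ exceeds its minimum.

\begin{lemma}\label{L:pencil}
\begin{itemize}
\item[(1)] The set ${\rm Sp}(\Gamma)$ is finite. If $X$ and $\Gamma$ are defined over $\Qb$, it is contained in $\Qb$. If a $\sigma$-linear isomorphism carries $(X,\Gamma)$ to $(X',\Gamma')$, then ${\rm Sp}(\Gamma')=\sigma({\rm Sp}(\Gamma))$.
\item[(2)] Let $e\neq0$ be a projector of $X$ and let $c\in\C$. Assume that $(x,cx)\in\Gamma$ for all $x\in eX$, and that $ey=c\,ex$ for all $(x,y)\in\Gamma$. Then $c\in{\rm Sp}(\Gamma)$. If $e=1$, then ${\rm Sp}(\Gamma)=\{c\}$.
\end{itemize}
\end{lemma}

\begin{proof}
The number $d_\Gamma(t)$ is the nullity of the map $\Gamma\to X$ given by $(x,y)\mapsto y-tx$. Let $k$ be the generic rank of this map. Then ${\rm Sp}(\Gamma)$ is the set of common zeros of its $k\times k$ minors. These are polynomials in $t$, not all zero. This proves (1).

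In (2), the assumptions give $\Gamma=\Gamma_0\oplus\Gamma_1$, where $\Gamma_0$ is the graph of $c$ on $eX$ and $\Gamma_1=\Gamma\cap(\ker e)^2$. Hence $d_\Gamma=d_{\Gamma_0}+d_{\Gamma_1}$. The function $d_{\Gamma_0}$ is positive at $c$ and zero elsewhere. The function $d_{\Gamma_1}$ takes its minimum at all but finitely many points. So $d_\Gamma(c)>\min d_{\Gamma_1}=\min d_\Gamma$. If $e=1$, then $\Gamma=\Gamma_0$.
\end{proof}

\subsection{The product of the ratios}\label{SS:product}

We prove the assertions of Theorem \ref{T:main} about $R(\Pi)$. Suppose first that $J_S(s)$ has a pole at $s=0$. Then $R(\Pi)=0$. In the setting of (3), the operator for ${}^\sigma\Pi$ also has a pole by Lemma \ref{L:finite}, so $R({}^\sigma\Pi)=0$.

Suppose now that there is no pole. By Lemma \ref{L:finite}, the map $J$ is non-zero and defined over $\Qb$. Fix a $\Qb$-rational vector $f\in I$ with $Jf\neq0$, and put
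\[
\Gamma=\left\{(x,y)\in\mathcal M\oplus\mathcal M\ \middle|\ (x\otimes f,\,y\otimes Jf)=(\res\eta,\,\bres\,\eta)\text{ for some }\eta\in H^q(G,E)^{K^S}\right\}.
\]
This subspace is defined over $\Qb$. By Theorem \ref{T:Eis}-(1), it contains $(x,cx)$ for all $x\in\mathcal M_0$. If $(x,y)\in\Gamma$, then Theorem \ref{T:Eis}-(2) gives $ey\otimes Jf=c\,ex\otimes Jf$, and so $ey=c\,ex$. Lemma \ref{L:pencil} now shows that
\[
c(\Pi)\in{\rm Sp}(\Gamma)\subset\Qb.
\]
This proves (1).

In the setting of (3), conjugation by $\sigma$ carries $\Gamma$ to the relation $\Gamma'$ formed with ${}^\sigma\Pi$ and the conjugate of $f$. This follows from \S\,\ref{SS:res} and Lemma \ref{L:finite}. By Lemmas \ref{L:conj} and \ref{L:pencil}, we have ${\rm Sp}(\Gamma')=\{c({}^\sigma\Pi)\}$. Hence $\sigma(c(\Pi))=c({}^\sigma\Pi)$, and so $\sigma(R(\Pi))=R({}^\sigma\Pi)$.

\subsection{Separation of the factors}

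Assume that $\Pi$ is globally generic. We use Shahidi's induction (cf.\,\cite{Sh}) in the following form. For $1\leq j\leq\ell$, the coroots $\alpha^\vee$ with $j\mid\<\varpi,\alpha^\vee\>$ form a root system of the same rank as $G$. Let $G_j$ be the split simply connected group with these coroots. The coroots of $M$ define a maximal Levi subgroup $M_j$ of $G_j$, with fundamental weight $\varpi/j$. The inclusion of coroot lattices gives a central isogeny $M_j\to M$.

Choose a form in $\Pi$ with non-zero Whittaker coefficient at the identity, and pull it back to $M_j(\A)$. It generates a sum of cuspidal representations, and one summand $\Pi_j$ is globally generic. We take $S$ large enough for all the $\Pi_j$. Then $\Pi_j$ is of type $(\lambda;j\w)$ and satisfies \eqref{E:crit} for $G_j$. Its $k$-th $L$-function is $L^S(s,\Pi,r_{jk})$.

The next lemma is due in substance to Kim and Shahidi (cf.\,\cite{KS}).

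\begin{lemma}\label{L:KS}
Put $L_i(s)=L^S(s,\Pi\otimes|\varpi|^{-\w/2},r_i)$. Each $L_i(s)$ is holomorphic for ${\rm Re}(s)\geq\frac12$ and non-zero for ${\rm Re}(s)\geq1$.
\end{lemma}

\begin{proof}
We argue by induction on $\ell$. For $i\geq2$, the assertion is the induction hypothesis for $(G_i,\Pi_i)$. By Lemma \ref{L:holo} below, the Eisenstein series of the unitary twist of $\Pi$ and the function
\[
C(s)=\prod_{i=1}^\ell L_i(is)/L_i(1+is)
\]
are holomorphic for ${\rm Re}(s)\geq0$. We have
\[
L_1(s)=C(s)\,L_1(1+s)\prod_{i\geq2}L_i(1+is)/L_i(is),
\]
and the last product is holomorphic for ${\rm Re}(s)\geq\frac12$. Starting in the region of convergence and moving left in steps of one, we see that $L_1(s)$ is holomorphic for ${\rm Re}(s)\geq\frac12$.

By Shahidi's formula \cite[Theorem 7.1.2]{Sh}, the Whittaker coefficient of the Eisenstein series is $\prod_iL_i(1+is)^{-1}$ times a product of Jacquet integrals at $S$. These integrals are entire, and can be made non-zero at any given point. So $\prod_iL_i(1+is)$ has no zero for ${\rm Re}(s)\geq0$. Each factor is finite there, so each factor is non-zero.
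\end{proof}

We have $L^S(s,\Pi,r_i)=L_i(s+i\w/2)$ with $\w\geq1$. Thus $L^S(0,\Pi,r_i)$ and $L^S(1,\Pi,r_i)$ are finite. The second is non-zero, and so is the first when $i\geq2$. Therefore
\[
R(\Pi_j)=R_j(\Pi)\prod_{k\geq2}R_{jk}(\Pi),\qquad R_i(\Pi)\neq0\quad(i\geq2).
\]
By \S\,\ref{SS:product}, each $R(\Pi_j)$ is algebraic. Descending induction on $j$ gives Theorem \ref{T:main}-(2).

The assumptions of (3) pass from $\Pi$ to $\Pi_j$. The Satake parameters of ${}^\sigma\Pi_j$ are the images of those of ${}^\sigma\Pi$, and $\sigma(R(\Pi_j))=R({}^\sigma\Pi_j)$ by \S\,\ref{SS:product}. The same induction shows that $R_j({}^\sigma\Pi)$ is finite and equal to $\sigma(R_j(\Pi))$. This finishes the proof of Theorem \ref{T:main}.

\subsection{Proof of Corollary \ref{C:GL}}

Choose $(G,M)$ from the table in \S\,\ref{SS:main}. Since $\widehat G$ is adjoint, $r_1$ is faithful. Its image is the image of $\prod_j\GL_{k_j}(\C)\times\C^\times$ under the twisted tensor product or exterior cube. Dually, we obtain a homomorphism $M\to\prod_j\GL_{k_j}\times\GL_1$ that is an isomorphism on derived groups.

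Twist the given representation of $\GL_{k_j}(\A)$ by $|\det|^{(1-k_j)/2}$, and take $\chi|\cdot|^m$ on $\GL_1$. Pull the product back to $M(\A)$, and let $\Pi$ be a globally generic summand. Then $L^S(s,\Pi,r_1)=L^S(s+m)$, and this normalization is compatible with $\Aut(\C)$ \cite{Cl}. The weights of $r_1$ generate the coroot lattice of $G$, so the exponents $\lambda_\tau$ are characters of $T$. By Clozel's purity lemma \cite[Lemme 4.9]{Cl}, $\Pi$ is of type $(\lambda;\w)$ for some $\w$. The position of $m$ gives $\w\geq1$, and one-sidedness gives \eqref{E:crit}. Now apply Theorem \ref{T:main}-(3). The last assertion follows because the denominators are finite and non-zero, by (2) applied to each conjugate of the data. \qed

\section{Local intertwining operators}\label{S:local}

\subsection{The archimedean places}

Let $v=\{\tau,\bar\tau\}$ and $E_v=E_{\tau,\C}\otimes E_{\bar\tau,\C}$. By induction in stages,
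\[
I_v=\Ind_P^G\Pi_v=\Ind_{B_MN}^G\chi_v,\qquad\bar I_v=\Ind_{\bar P}^G\Pi_v=\Ind_{B_M\bar N}^G\chi_v.
\]
We work with $K_v$-finite vectors. A principal series of a complex group is reducible only if $a_{\tau,\alpha}$ and $a_{\bar\tau,\alpha}$ are non-zero integers of the same sign for some root $\alpha$ (Zhelobenko, see \cite{Du}). Here their product is negative for every root. So $I_v$ and $\bar I_v$ are irreducible.

We evaluate cochains at the identity, restrict them to the parabolic subalgebra, and project to $W_v$ or $\bar W_v$. By \cite[III.3.3]{BW}, this gives isomorphisms of lines
\begin{align*}
\kappa_v&:H^{b_0+n}(\g_v,K_v;I_v\otimes E_v)\longrightarrow H^{b_0}(\m_v,K_{M,v};\Pi_v\otimes\delta^{1/2}\otimes W_v),\\
\bar\kappa_v&:H^{b_0+n}(\g_v,K_v;\bar I_v\otimes E_v)\longrightarrow H^{b_0}(\m_v,K_{M,v};\Pi_v\otimes\delta^{-1/2}\otimes\bar W_v).
\end{align*}
The integral $J_v(0)$ converges because $\w>0$. Define $J_v^\circ$ by
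\begin{equation}\label{E:norm}
J_v(0)=\prod_{\alpha\text{ in }N}\frac{2\pi}{\max(a_{\tau,\alpha},a_{\bar\tau,\alpha})}\cdot J_v^\circ.
\end{equation}
The use of rational structures on Harish-Chandra modules in the next proof goes back to Harder (cf.\,\cite{HR}, \cite{Ra}).

\begin{prop}\label{P:arch}
There is a unique isomorphism $\phi_v:W_v\otimes\delta_v\to\bar W_v$ of $M\times M$-modules such that $\bar\kappa_v\circ J_v^\circ=\phi_v\circ\kappa_v$. It is defined over $\Q$. The product $\phi=\bigotimes_v\phi_v$ is defined over $\Qb$. If $F$ is a CM field, then $\sigma\in\Aut(\C)$ carries the map $\phi$ for $\lambda$ to the map $\phi$ for ${}^\sigma\!\lambda$.
\end{prop}

\begin{proof}
The complexification of $K_v$ is $\{(g,\theta g)\}\subset G\times G$, which is defined over $\Q$. Let $B'\supset T$ be a Borel subgroup. Call a vector in $\Ind_{B'}^G\chi_v$ rational if its restriction to $K_v$ is a regular function defined over $\Q$. Over $\Q$ we have $\g\oplus\g=(\mathfrak b'\oplus\mathfrak b')+\mathfrak k_v$, and the differential of $\chi_v\delta_{B'}^{1/2}$ is rational. So a vector is rational if and only if its derivatives at the identity along the rational enveloping algebra of $\g\oplus\g$ are rational. The rational vectors therefore form a $\Q$-structure on the $(\g_v,K_v)$-module. The same construction applies to $M$. The maps $\kappa_v$ and $\bar\kappa_v$ involve only restriction of functions and Kostant's projection, so they are defined over $\Q$.

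The lowest $K_v$-type has extremal weight $\lambda_\tau-\lambda_{\bar\tau}$ and multiplicity one. Let $f_{B'}$ be the vector whose restriction to $K_v$ is the diagonal matrix coefficient of this weight, with $f_{B'}(1)=1$. It is rational.

Factor $J_v(0)$ into rank one operators along a minimal gallery from $B_MN$ to $B_M\bar N$. There is one operator for each root $\alpha$ in $N$. It sends one vector $f_{B'}$ to a multiple of the next, and we find the multiple by evaluating at the identity. Write $a=a_{\tau,\alpha}$ and $a'=a_{\bar\tau,\alpha}$. The Iwasawa decomposition in $\SL_2(\C)$ gives the value
\[
\int_\C(1+|z|^2)^{-1-(a+a')/2}\,(1+|z|^2)^{-|a-a'|/2}\,2\,dx\,dy=\frac{2\pi}{\max(a,a')}.
\]
Thus $J_v^\circ f_{B_MN}=f_{B_M\bar N}$. By irreducibility, $J_v^\circ$ is an isomorphism, and it is the only homomorphism with this property. So it is defined over $\Q$.

It follows that $\bar\kappa_vJ_v^\circ\kappa_v^{-1}$ is a rational isomorphism of lines. The space $\Hom_{M\times M}(W_v\otimes\delta_v,\bar W_v)$ is also a line. This gives the existence, uniqueness and rationality of $\phi_v$.

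Each $\phi_v$ preserves degrees, so $\phi$ does not depend on an ordering of the places. Nor does $\phi_v$ depend on which embedding above $v$ is called $\tau$. If $F$ is a CM field, then $\sigma$ maps the pair $\{\tau,\bar\tau\}$ to a pair of conjugate embeddings, on which ${}^\sigma\!\lambda$ takes the values $\lambda_\tau,\lambda_{\bar\tau}$. The rational map $\phi_v$ depends only on these two values. This proves the last assertion.
\end{proof}

\subsection{The finite places}

\begin{lemma}\label{L:finite}
Let $v$ be a finite place. The operator $J_v(s)$ has no zero. Conjugation by $\sigma\in\Aut(\C)$, applied to the coefficients of rational functions in $q_v^{-s}$, carries $J_v(s)$ to the operator attached to ${}^\sigma(\Pi_v^\natural)$. In particular, having a pole at $s=0$ is invariant under $\sigma$. If there is no pole, then $J_v(0)$ is defined over $\Qb$ and is compatible with $\sigma$.
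\end{lemma}

\begin{proof}
On sections supported in the open cell $P\bar N$ the integral has compact support. It can be made non-zero there at any given $s$. This proves the first assertion, and the same argument applies at the archimedean places.

Write both representations as unnormalized inductions of twists of $\Pi_v^\natural$, and realize them on $G(\mathcal O_v)$. Decompose $\bar N(F_v)$ according to the value of $|\varpi|$ on the $M$-part of the Iwasawa decomposition. The pieces are open and compact. So for ${\rm Re}(s)$ large, the matrix coefficients of $J_v(s)$ are power series in $q_v^{-s}$. Each coefficient is a finite sum of values of the section, with rational weights, and its formation commutes with $\sigma$. These series represent rational functions \cite[IV.1.1]{Wd}. The remaining assertions follow.
\end{proof}

\section{Eisenstein classes}\label{S:Eis}

\subsection{Holomorphy}

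For $\varphi\in\Ind_P^G\mathcal A_\Pi$, let $\varphi_s$ be the flat section through $\varphi$ in the direction $|\varpi|^s$, and let $\mathcal E(\varphi,s)$ be its Eisenstein series. The unitary axis is ${\rm Re}(s)=-\w/2$. Let $J_\A(s)$ be the global intertwining operator from $P$ to $\bar P$. It acts as the identity on the multiplicity space of $\Pi$ in $\mathcal A_\Pi$. On $K^S$-fixed vectors, Langlands' formula \cite{La} reads
\begin{equation}\label{E:Langlands}
J_\A(s)=|D_F|^{-n/2}\prod_{i=1}^\ell\frac{L^S(is,\Pi,r_i)}{L^S(is+1,\Pi,r_i)}\cdot\bigotimes_{v\mid\infty}J_v(s)\otimes J_S(s).
\end{equation}

\begin{lemma}\label{L:holo}
The series $\mathcal E(\varphi,s)$, the operator $J_\A(s)$ and the product of ratios in \eqref{E:Langlands} are holomorphic for ${\rm Re}(s)\geq-\w/2$.
\end{lemma}

\begin{proof}
An Eisenstein series from a cuspidal representation of a maximal Levi subgroup is holomorphic on the unitary axis. It can have a pole to the right of the axis only if a non-trivial element of $N_G(M)/M$ carries $\Pi$ to a twist $\Pi\otimes|\varpi|^t$. The same holds for $J_\A(s)$ \cite[IV.1.11 and IV.3.12]{MW95}. Such an element would preserve the orbit of $\lambda_\tau-\lambda_{\bar\tau}$ under the Weyl group of $M$. This is impossible, because $\lambda_\tau-\lambda_{\bar\tau}$ is regular for $G$ by \eqref{E:crit}. The last assertion follows from \eqref{E:Langlands}, since the local operators have no zeros.
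\end{proof}

\subsection{Proof of Theorem \ref{T:Eis}}

Lemma \ref{L:holo} shows that $R(\Pi)$ is finite. If $J_S(s)$ has a pole at $s=0$, then \eqref{E:Langlands} forces $R(\Pi)=0$. Assume that there is no pole. By \eqref{E:c}, \eqref{E:norm} and \eqref{E:Langlands}, we have on $K^S$-fixed vectors
\begin{equation}\label{E:global}
J_\A(0)=c(\Pi)\cdot\bigotimes_{v\mid\infty}J_v^\circ\otimes J.
\end{equation}

We begin with assertion (1). The maps $\kappa_v$ and the K\"unneth formula give an identification
\[
H^q(\g_\infty,K;\Ind_P^G\mathcal A_\Pi\otimes E)^{K^S}=\mathcal M_0\otimes I.
\]
So $\varphi\mapsto\mathcal E(\varphi,0)$ induces a map ${\rm Eis}:\mathcal M_0\otimes I\to H^q(G,E)^{K^S}$.

The constant term of $\mathcal E(\varphi,0)$ along $P$ is $\varphi$, and its constant term along $\bar P$ is $J_\A(0)\varphi$, except that each has one further term if $P$ and $\bar P$ are conjugate. The further terms belong to the conjugate of $\Pi$ by the non-trivial element of $N_G(M)/M$. As $\lambda_\tau$ is regular, this conjugate has a different infinitesimal character from $\Pi$. By Wigner's lemma it contributes nothing to the summands attached to $W$ and $\bar W$. Proposition \ref{P:arch} and \eqref{E:global} now give
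\begin{equation}\label{E:Eis}
\res({\rm Eis}(x\otimes f))=x\otimes f,\qquad\bres({\rm Eis}(x\otimes f))=c(\Pi)\,x\otimes Jf.
\end{equation}
No K\"unneth sign appears, because the local degrees $(b_0,n)$ are the same for $P$ and for $\bar P$. This proves (1).

We turn to (2). By Franke's theorem \cite[Theorem 18]{Fr}, the group $H^q(G,E)$ is the $(\g_\infty,K)$-cohomology of the space of automorphic forms, tensored with $E$. That space is a direct sum over cuspidal supports \cite[Theorem 1.4]{FS}, and it suffices to check (2) on each summand. If the support is not the class of $(M,\Pi)$, then the constant terms along $P$ and $\bar P$ have no cuspidal component of type $\Pi$. Both sides of (2) then vanish.

The remaining summand is spanned by the Taylor coefficients at $s=0$ of the series $\mathcal E(\varphi,s)$, since these are holomorphic there. Put $h=\log|\varpi|$. The map that sends $\partial_s^k\varphi_s|_{s=0}$ to $\partial_s^k\mathcal E(\varphi,s)|_{s=0}$ is an equivariant surjection from
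\[
\Ind_P^G(\mathcal A_\Pi\otimes\C[h])
\]
onto this summand. It is injective, because the part of type $\Pi$ of the constant term along $P$ is a left inverse. By \cite[III.3.3]{BW}, the cohomology of the summand in degree $q$ is induced from
\[
H^b(\m_\infty,K_M;\mathcal A_\Pi\otimes\delta^{1/2}\otimes W\otimes\C[h]).
\]
Write $\m_\infty=\m^1\oplus\mathfrak a$, where $\m^1=\ker dh$ and $\mathfrak a$ is the Lie algebra of the central subgroup $\R_{>0}$. The line $\mathfrak a$ acts trivially on $\mathcal A_\Pi\otimes\delta^{1/2}\otimes W$, and by $d/dh$ on $\C[h]$. So $H^\bullet(\mathfrak a,\C[h])$ consists of the constants in degree zero. The $(\m^1,K_M)$-cohomology vanishes below degree $b$ by \S\,\ref{SS:Levi}. Hence the inclusion $\C\subset\C[h]$ induces an isomorphism in degree $b$.

Every $K^S$-fixed class of degree $q$ in this summand therefore lies in the image of ${\rm Eis}$. For these classes, assertion (2) follows from \eqref{E:Eis}. \qed

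\end{document}
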